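# Non-uniqueness for the three-dimensional Cahn–Hilliard equation with non-degenerate mobility

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finite-energy solutions of the Cahn–Hilliard equation are unique when the mobility is constant. In two dimensions they are also unique for smooth, positive, concentration-dependent mobilities. We show that this is false in three dimensions. For a set of positive mobilities that is open and dense in the uniform topology, and hence contains polynomials, there is a bounded $H^1$ initial datum with a continuum of solutions. All of them satisfy the energy identity, and no forcing is used. The result holds for logarithmic and polynomial potentials, under Neumann conditions and under the dynamic boundary conditions of Liu–Wu and Knopf–Lam. For the quartic potential it also holds for the regularised mobility $\max\{1-u^2,\varepsilon\}$. In that case, under Neumann conditions, the requirement $\nabla\mu\in L^r_tL^2_x$ guarantees uniqueness exactly when $r\ge 8/3$.

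## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a bounded smooth domain with boundary $\Gamma$. We consider

$$u_t=\operatorname{div}(m(u)\nabla\mu),\qquad \mu=-\Delta u+F'(u)\quad\text{in }\Omega,\qquad \partial_{\mathbf n}\mu=0\quad\text{on }\Gamma, \tag{1}$$

with a continuous, strictly positive mobility $m$. The main examples of $F$ are the quartic potential $\frac14(1-u^2)^2$ and the logarithmic potential

$$\tfrac{\theta}{2}\big[(1+u)\log(1+u)+(1-u)\log(1-u)\big]-\tfrac{\theta_0}{2}u^2 .$$

The second boundary condition is either

$$\partial_{\mathbf n}u=0 \tag{N}$$

or the dynamic condition of Knopf and Lam [8],

$$v_t=m_\Gamma\Delta_\Gamma\mu_\Gamma,\qquad \mu_\Gamma=-\kappa\Delta_\Gamma v+G'(v)+\alpha\,\partial_{\mathbf n}u,\qquad K\partial_{\mathbf n}u=\alpha v+\beta-u. \tag{D}$$

In (D) we assume that $\Gamma$ is connected and that $m_\Gamma,\kappa>0$, $K\ge0$, $\alpha\ne0$ and $\beta$ are constants. The case $K=\beta=0$, $\alpha=1$ is the Liu–Wu model [10]. The energy is

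$$E=\int_\Omega\tfrac12|\nabla u|^2+F(u)+\int_\Gamma\tfrac\kappa2|\nabla_\Gamma v|^2+G(v)+\tfrac1{2K}(\alpha v+\beta-u)^2 .$$

Throughout, surface terms and surface components are omitted in case (N), and terms containing $1/K$ are omitted if $K=0$.

### Previous results

For constant mobility, uniqueness of weak solutions under (N) is classical. Knopf and Lam [8] proved it under (D) in dimensions two and three. Knopf and Stange [9] treated more general bulk–surface systems, obtaining existence for variable mobilities and uniqueness for constant ones.

For variable non-degenerate mobility, the following is known.

- Elliott and Garcke [6] and Barrett and Blowey [2] constructed global weak solutions under (N).
- In three dimensions, Barrett and Blowey [2] proved uniqueness under the additional conditions $\mu\in L^{8/3}_tH^1$, $u\in L^8_tH^2$ and $u_t\in L^{8/5}_tL^2$. These hold for a short time if the datum is regular.
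- Schimperna [11] proved the energy identity and constructed global attractors in a framework that does not require uniqueness.
- Conti, Galimberti, Gatti and Giorgini [3] pointed out that uniqueness of weak solutions had remained open, and proved it in two dimensions for $m\in C^2$. Stange [12] extended their theorem to two-dimensional bulk–surface systems with $K>0$.
- Conti, Gatti, Giorgini and Schimperna [4] allow nonlinear diffusion as well. In three dimensions they obtain local strong well-posedness, and global strong solutions near energy minimisers.

To my knowledge, uniqueness of weak solutions in three dimensions has remained open. We answer the question in the negative.

### New results

Call a compact interval $J$ with non-empty interior *admissible* if $F$ and $G((\cdot-\beta)/\alpha)$ are $C^2$ in a neighbourhood of $J$. For the logarithmic potential, solutions with values in an admissible interval are strictly separated from the pure phases.

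**Definition.** *Uniqueness fails in $J$* if there are $T>0$, an initial datum, and a continuum of distinct solutions on $[0,T]$ with this datum, such that the following hold.

1. The datum $u_0\in H^1(\Omega)$ is smooth except at one interior point and equals a constant $c$ near $\Gamma$. The surface datum is $v_0=(c-\beta)/\alpha$.
2. The functions $u$ and $\alpha v+\beta$ take values in $J$ and are continuous for $t>0$.
3. For every $1\le r<8/3$,
$$u\in C([0,T];H^1)\cap H^1(0,T;(H^1)')\cap L^r(0,T;H^3),\qquad \mu\in L^r(0,T;H^1),$$
and likewise for $v,\mu_\Gamma$ on $\Gamma$.
4. We have $\langle u_t,\varphi\rangle=-\int_\Omega m(u)\nabla\mu\cdot\nabla\varphi$ for all $\varphi\in H^1(\Omega)$ and almost every $t$, and likewise for $v_t$. The equations for $\mu,\mu_\Gamma$ and the boundary condition for $u$ hold almost everywhere.
5. For every $t\le T$,
$$E(t)+\int_0^t\Big(\int_\Omega m(u)|\nabla\mu|^2+\int_\Gamma m_\Gamma|\nabla_\Gamma\mu_\Gamma|^2\Big)=E(0).$$

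The next two theorems hold under either (N) or (D). We write $C_+(I)$ for the positive continuous functions on $I$ with the uniform topology.

**Theorem 1 (generic mobilities).** *Let $I$ be admissible. There is an open dense set $\mathcal O\subset C_+(I)$ such that uniqueness fails in $I$ for every $m\in\mathcal O$.*

If $I\subset[-1,1]$, the restriction map $C_+([-1,1])\to C_+(I)$ is continuous and open. So, for the logarithmic potential, uniqueness fails on an open dense subset of $C_+([-1,1])$. In particular it fails for some polynomial mobilities arbitrarily close to $1$ on $[-1,1]$.

**Theorem 2 (explicit mobilities).** *Let $\ell\ge1$, $m_0>0$ and $u_*\in\mathbb R$.*

*(a) Let $F,G\in C^2(\mathbb R)$. Suppose that $m=m_0$ on $(-\infty,u_*]$ and that, for some $m_1>0$,*
$$m(u)=m_0+(m_1+o(1))(u-u_*)^\ell\qquad\text{as }u\downarrow u_*.$$
*Then uniqueness fails in some compact interval.*

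*(b) Let $u_*$ be an interior point of an admissible interval $I$. Then uniqueness fails in $I$ for $m(u)=m_0+m_1(u-u_*)_+^\ell$ whenever $m_1$ is sufficiently large.*

Part (a), with $u_*=-1$, covers the regularisations $\max\{1-u^2,\varepsilon\}$ and $\varepsilon+(1-u^2)_+^\ell$ of the degenerate mobility, for every $\varepsilon\in(0,1)$. The data in (a) have large amplitude.

The exponent $8/3$, which already appears in [2], is optimal. A standard energy argument gives the following complement.

**Theorem 3.** *Assume (N). Let $F\in C^3(\mathbb R)$ satisfy $|F'''(u)|\le C(1+|u|)$, and let $m$ be Lipschitz and bounded between positive constants. Let $u_1,u_2\in L^\infty_tH^1\cap H^1_t(H^1)'$ be weak solutions with $\mu_1,\mu_2\in L^2_tH^1$ and the same datum. If $\nabla\mu_1\in L^{8/3}(0,T;L^2)$, then $u_1=u_2$.*

We do not claim that uniqueness fails for every non-constant mobility, or for smooth data.

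### The mechanism

A function homogeneous of degree zero is invariant under the scaling of $u_t=-\operatorname{div}(m(u)\nabla\Delta u)$. If it is smooth on the sphere and non-constant, it has locally finite energy in three dimensions, but not in two.

We choose such a datum whose biharmonic heat flow has a very flat maximum. We then arrange that $m$ increases slightly near the maximal value. The extra flux is confined to a thin moving disc, and it deposits mass where the maximum will be at later times. In a singular limit this feedback is described by a scalar Volterra equation. That equation has an unstable equilibrium, whose growing mode $t^\lambda$ vanishes at $t=0$ and parametrises our solutions.

The idea of deriving non-uniqueness from instability in similarity variables comes from Jia and Šverák [7]. Albritton, Brué and Colombo [1] carried it out for the forced Navier–Stokes equations.

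## 2. The biharmonic heat kernel

Set

$$b(\sigma)=\frac1{2\pi}\int_{\mathbb R}e^{i\sigma\xi-\xi^4}d\xi,\qquad V(\sigma)=2\int_0^\sigma b,\qquad B(x)=\frac1{(2\pi)^3}\int_{\mathbb R^3}e^{ix\cdot\xi-|\xi|^4}d\xi .$$

The fundamental solution of $\partial_t+\Delta^2$ in $\mathbb R^3$ is $B_t(x)=t^{-3/4}B(x/t^{1/4})$. We also write $B(r)$ for the radial profile of $B$.

The function $b$ is even, real analytic and Schwartz. Integration by parts gives

$$b'''(\sigma)=\tfrac14\sigma\, b(\sigma). \tag{2}$$

Since $b(0)>0$ and $\int\sigma^2b=0$, the function $b$ has a first positive zero $\sigma_0$. Put $V_*=V(\sigma_0)>0$.

**Lemma 4.** *We have $V''(\sigma_0)<0$ and $p:=V'''(\sigma_0)>0$. For some $c_0>0$,*
$$V_*-V(\sigma)\ge c_0\min\{1,(\sigma-\sigma_0)^2\}\qquad(\sigma\in\mathbb R). \tag{3}$$
*Moreover, $B'(r)<0$ for $0<r\le\sigma_0$.*

*Proof.* Let $\sigma>0$ be a zero of $b$. Multiply (2) by $b$, and separately by $b''$, and integrate over $(\sigma,\infty)$. This gives

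$$b'(\sigma)^2=\tfrac12\int_\sigma^\infty r\,b(r)^2dr,\qquad b''(\sigma)^2=\tfrac12\int_\sigma^\infty r\,b'(r)^2dr .$$

The first identity shows that $b'(\sigma_0)<0$.

By (2), every positive critical point of $b''$ is a zero of $b$. By the second identity, $|b''|$ is strictly decreasing along these zeros. Since $b''\to0$ at infinity, it follows that $|b''(\sigma)|<|b''(\sigma_0)|$ for all $\sigma>\sigma_0$. By (2) again, $b''$ decreases immediately to the right of $\sigma_0$. Hence $b''(\sigma_0)>0$.

For $\sigma_1\in\{0,\sigma_0\}$ and $\sigma>\sigma_1$, equation (2) and integration by parts give

$$V(\sigma)-V(\sigma_1)=8\,\frac{b''(\sigma)-b''(\sigma_1)}{\sigma}+8\int_{\sigma_1}^\sigma\frac{b''(r)-b''(\sigma_1)}{r^2}\,dr .$$

For $\sigma_1=\sigma_0$, both terms are negative and the second decreases with $\sigma$. For $\sigma_1=0$, both are non-negative, because

$$b''(r)-b''(0)=\frac1{2\pi}\int\xi^2(1-\cos r\xi)e^{-\xi^4}d\xi\ge0 .$$

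As $V$ is odd, we obtain $V\le0$ on $(-\infty,0]$. Finally, $V$ is strictly increasing on $[0,\sigma_0]$ and $V''(\sigma_0)<0$. Together these facts prove (3).

The one-dimensional marginal of $B$ is $b$, that is, $b(\sigma)=2\pi\int_{|\sigma|}^\infty B(r)r\,dr$. Thus $B(r)=-b'(r)/(2\pi r)$. Since $(rb''-b')'=r^2b/4$, we get

$$B'(r)=-\frac1{8\pi r^2}\int_0^r\sigma^2b(\sigma)\,d\sigma<0\qquad(0<r\le\sigma_0).\qquad\square$$

## 3. A self-similar profile and its feedback kernel

Fix a smooth radial probability density $\rho$ with compact support in the unit disc of $\mathbb R^2$. For small $h>0$, define the unit vectors $\theta_h(\xi)=\big(h^2\xi,\sqrt{1-h^4|\xi|^2}\big)$ and the functions

$$g_h(x)=\int\operatorname{sign}(x\cdot\theta_h(\xi))\rho(\xi)\,d\xi,\qquad U_h(y)=\int V(y\cdot\theta_h(\xi))\rho(\xi)\,d\xi .$$

Both functions are odd, and $|U_h|\le V_*$. Fubini's theorem gives $(B_t*g_h)(x)=U_h(x/t^{1/4})$.

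The function $g_h$ is homogeneous of degree zero and smooth off the origin. Indeed, $\theta_h$ pushes $\rho$ forward to a smooth density $\rho_h$ on $S^2$, and $g_h(Oe_3)=\int_{S^2}\operatorname{sign}(\theta_3)\rho_h(O\theta)\,d\theta$ is smooth in $O\in SO(3)$.

Split $g_h$ into a compactly supported part and a part vanishing near the origin, and convolve each with the Schwartz function $B$. This yields

$$|\nabla^jU_h(y)|\le C_{h,j}(1+|y|)^{-j}\qquad(j\ge0). \tag{4}$$

Let $y_0=\sigma_0e_3$. For $z=(z',z_3)\in\mathbb R^3$, set

$$Y_h(z)=y_0+(hz',h^3z_3),\qquad Q_h(z)=h^{-6}\big(V_*-U_h(Y_h(z))\big)\ge0 .$$

The Jacobian of $Y_h$ is $h^5$.

**Lemma 5.**

*(a) As $h\to0$, $Q_h$ converges locally uniformly to a positive definite quadratic form $Q$.*

*(b) There is $c_1>0$ such that $Q_h(z)\ge c_1\min\{|z|^2,h^{-6}\}$ for $|z|\ge1$ and all small $h$.*

*(c) We have $|\nabla\Delta U_h|\le\|V'''\|_\infty$, and $(\nabla\Delta U_h)(Y_h(z))\to pe_3$ locally uniformly in $z$.*

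*Proof.* Uniformly for $|\xi|\le1$,

$$h^{-3}\big(Y_h(z)\cdot\theta_h(\xi)-\sigma_0\big)=z_3+z'\cdot\xi+O(h+h^4|z|). \tag{5}$$

Taylor's formula gives (a), with $Q(z)=\frac12|V''(\sigma_0)|\int(z_3+z'\cdot\xi)^2\rho(\xi)\,d\xi$.

This form is positive definite, and $(z_3+z'\cdot\xi)^2\le2|z|^2$. Hence there is $c_2>0$, independent of $z$, such that $|z_3+z'\cdot\xi|\ge c_2|z|$ on a set of $\rho$-measure at least $c_2$. For $|z|\ge1$ and small $h$, the error in (5) is at most $c_2|z|/2$. Now (3) gives (b).

Part (c) follows from $\nabla\Delta U_h(y)=\int V'''(y\cdot\theta_h)\,\theta_h\,\rho\,d\xi$. $\square$

For $0<\tau<1$, define

$$\mathbf k(x,y,\tau)=\frac1{1-\tau}(\nabla B)\Big(\frac{x-\tau^{1/4}y}{(1-\tau)^{1/4}}\Big),$$

$$k(\tau)=-p\,e_3\cdot\mathbf k(y_0,y_0,\tau)=-\frac p{1-\tau}\,B'\Big(\sigma_0\frac{1-\tau^{1/4}}{(1-\tau)^{1/4}}\Big).$$

We have $0<1-\tau^{1/4}\le1-\tau$ and $B'(r)=O(r)$. So Lemma 4 gives

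$$0<k(\tau)\le C(1-\tau)^{-1/4}. \tag{6}$$

**Lemma 6.** *The integral $\int_0^1|\mathbf k(x,y,\tau)|\,d\tau$ is bounded uniformly for $x\in\mathbb R^3$ and $|y|\le2\sigma_0$. For every fixed $R$,*

$$\lim_{h\to0}\ \sup_{|\tilde z|\le R}\int_{|z|\le R}\int_0^1\Big|\mathbf k(Y_h(\tilde z),Y_h(z),\tau)\cdot(\nabla\Delta U_h)(Y_h(z))+k(\tau)\Big|\,d\tau\,dz=0 .$$

*Proof.* Write $\mathbf k=\mathbf k_0+\mathbf k_1$, where

$$\mathbf k_0=(1-\tau)^{-1}(\nabla B)\big((x-y)(1-\tau)^{-1/4}\big).$$

The vector $\mathbf k_0$ is parallel to $x-y$ and vanishes if $x=y$. The substitution $r=|x-y|(1-\tau)^{-1/4}$ gives

$$\int_0^1|\mathbf k_0|\,d\tau\le4\int_0^\infty|B'(r)|\frac{dr}r<\infty .$$

The mean value theorem gives $|\mathbf k_1|\le C|y|(1-\tau)^{-1/4}$. This proves the first claim.

By that claim and Lemma 5(c), we may replace $\nabla\Delta U_h$ by $pe_3$ in the second. For $x=Y_h(\tilde z)$ and $y=Y_h(z)$,

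$$\int_0^1|e_3\cdot\mathbf k_0|\,d\tau\le C\frac{|x_3-y_3|}{|x'-y'|}\le\frac{CRh^2}{|\tilde z'-z'|}.$$

The integral of the right-hand side over $|z|\le R$ is $O(h^2)$. Finally, dominated convergence shows that $\mathbf k_1(x,y,\cdot)\to\mathbf k_1(y_0,y_0,\cdot)=\mathbf k(y_0,y_0,\cdot)$ in $L^1(0,1)$ as $x,y\to y_0$. $\square$

On the space $C_b(0,T]$ of bounded continuous functions, define

$$(\mathcal Ka)(t)=\int_0^1k(\tau)\,a(t\tau)\,d\tau .$$

**Lemma 7.** *There are $\nu,\lambda,C_{\mathcal R}>0$ with $(I-\nu\mathcal K)t^\lambda=0$ and with the following property. For every $T>0$ there is a linear operator $\mathcal R$ on $C_b(0,T]$ such that*
$$(I-\nu\mathcal K)\mathcal Rf=f,\qquad(\mathcal Rf)(T)=0,\qquad\|\mathcal Rf\|_\infty\le C_{\mathcal R}\|f\|_\infty .$$
*On uniformly bounded sets, $\mathcal K$ and $\mathcal R$ are continuous for locally uniform convergence on $(0,T]$. In this topology $\mathcal K$ maps uniformly bounded sets to relatively compact sets.*

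*Proof.* The function $\hat k(\lambda)=\int_0^1k(\tau)\tau^\lambda d\tau$ is holomorphic for $\operatorname{Re}\lambda>-1$. The real analytic function $\xi\mapsto\operatorname{Im}\hat k(i\xi)$ has derivative $\int_0^1 k\log\tau<0$ at zero, so it has only countably many real zeros. We can therefore choose $\nu>1/\hat k(0)$ such that $\nu\hat k(i\xi)\ne1$ for all $\xi\in\mathbb R$.

Since $\hat k(\lambda)\to0$ as $\lambda\to+\infty$, there is $\lambda>0$ with $\nu\hat k(\lambda)=1$. This means that $(I-\nu\mathcal K)t^\lambda=0$.

In the variable $\log t$, the operator $\mathcal K$ is convolution with an $L^1(\mathbb R)$ function whose Fourier transform is $\hat k(i\xi)$. Wiener's lemma states that if $\phi\in L^1(\mathbb R)$ and $1-\hat\phi$ has no real zero, then $(1-\hat\phi)^{-1}=1+\hat\varrho$ for some $\varrho\in L^1(\mathbb R)$. Thus $I-\nu\mathcal K$ has an inverse $I+\varrho\,*$ on the whole line.

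Extend $f$ by $f(T)$ for $t>T$, apply this inverse, and call the restriction to $(0,T]$ of the result $\mathcal R_0f$. Since $\mathcal K$ uses only past values, $(I-\nu\mathcal K)\mathcal R_0f=f$. Set

$$\mathcal Rf=\mathcal R_0f-(\mathcal R_0f)(T)\,(t/T)^\lambda,\qquad C_{\mathcal R}=2(1+\|\varrho\|_{L^1}).$$

The last assertions follow from dominated convergence, continuity of translation in $L^1$, and the Arzelà–Ascoli theorem. $\square$

## 4. Linear theory in $\Omega$

For $j\in L^2(\Omega;\mathbb R^3)$, define $\operatorname{Div}j\in H^1(\Omega)'$ by $\langle\operatorname{Div}j,\varphi\rangle=-\int_\Omega j\cdot\nabla\varphi$. Define $\operatorname{Div}_\Gamma$ in the same way. Let $\mathcal N$ and $\mathcal N_\Gamma$ be the inverses of $-\Delta$ with Neumann conditions and of $-\Delta_\Gamma$, acting on elements of mean zero.

We use the gradient-flow setting of [8]. Let $\mathcal H$ consist of the pairs $(f,g)\in H^1(\Omega)'\times H^1(\Gamma)'$ whose components both have mean zero, with

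$$\|(f,g)\|_{\mathcal H}^2=\|\nabla\mathcal Nf\|_2^2+m_\Gamma^{-1}\|\nabla_\Gamma\mathcal N_\Gamma g\|_2^2 .$$

Then $\|(\operatorname{Div}j,0)\|_{\mathcal H}\le\|j\|_2$, and a similar bound holds on $\Gamma$.

Let $\mathcal V$ consist of the mean-zero pairs $\mathbf w=(w,w_\Gamma)\in H^1(\Omega)\times H^1(\Gamma)$, subject to $w|_\Gamma=\alpha w_\Gamma$ if $K=0$. The quadratic form

$$\mathfrak a(\mathbf w)=\|\nabla w\|_2^2+\kappa\|\nabla_\Gamma w_\Gamma\|_2^2+K^{-1}\|\alpha w_\Gamma-w\|_{L^2(\Gamma)}^2$$

is coercive on $\mathcal V$, which is dense in $\mathcal H$. It therefore defines a positive self-adjoint operator $\mathcal A$ in $\mathcal H$. The equation $\mathcal A\mathbf w=(f,g)$ is the weak form of

$$-\Delta w=\mathcal Nf+\text{const},\qquad-\kappa\Delta_\Gamma w_\Gamma+\alpha\partial_{\mathbf n}w=m_\Gamma^{-1}\mathcal N_\Gamma g+\text{const},\qquad K\partial_{\mathbf n}w=\alpha w_\Gamma-w .$$

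The constants are Lagrange multipliers for the mean constraints. In case (N), the boundary condition is $\partial_{\mathbf n}w=0$.

Both components of $\mathbf w$ lie in $H^3$. Under (N) this is standard. Under (D) it follows by applying scalar elliptic regularity alternately in $\Omega$ and on $\Gamma$:

- If $K=0$, start from $\partial_{\mathbf n}w\in H^{-1/2}$. We obtain successively $w_\Gamma\in H^{3/2}$, $w\in H^2$, $w_\Gamma\in H^{5/2}$, $w\in H^3$ and $w_\Gamma\in H^3$.
- If $K>0$, start from $\partial_{\mathbf n}w\in H^{1/2}$. We obtain $w\in H^2$ and $w_\Gamma\in H^{5/2}$, then $\partial_{\mathbf n}w\in H^{3/2}$, and then $w,w_\Gamma\in H^3$.

Thus $D(\mathcal A)$ consists of the mean-zero $H^3$ pairs satisfying the boundary condition. We have $\|\mathbf w\|_{H^3}\le C\|\mathcal A\mathbf w\|_{\mathcal H}$, and

$$\mathcal A\mathbf w=\big(\operatorname{Div}\nabla\Delta w,\ m_\Gamma\Delta_\Gamma(\kappa\Delta_\Gamma w_\Gamma-\alpha\partial_{\mathbf n}w)\big).$$

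We use Agmon's inequality in the form

$$\|\mathbf w\|_\infty\le C\|\mathbf w\|_{H^1}^{3/4}\|\mathbf w\|_{H^3}^{1/4}. \tag{7}$$

Together with the spectral theorem and interpolation, it gives

$$t^{1/2}\|e^{-t\mathcal A}f\|_{H^1}+t^{5/8}\|e^{-t\mathcal A}f\|_\infty+t^{3/4}\|e^{-t\mathcal A}f\|_{H^2}+t\|e^{-t\mathcal A}f\|_{H^3}\le C\|f\|_{\mathcal H}. \tag{8}$$

Let $T\le1$. For a function $f$ on $(0,T)$ with values in $\mathcal H$ or in $L^2$, put

$$[f]=\sup_{0<t\le T}t^{3/8}\Big(\frac1t\int_{t/2}^t\|f(\tau)\|^{10}d\tau\Big)^{1/10}.$$

The functions with $[f]<\infty$ form a Banach space. Hölder's inequality on dyadic intervals shows that this space embeds in $L^r(0,T)$ for every $r<8/3$. It also shows that

$$\int_0^t(t-\tau)^{-\gamma}\|f(\tau)\|\,d\tau\le Ct^{5/8-\gamma}[f]\qquad(0\le\gamma\le\tfrac78), \tag{9}$$

where we used $\frac78\cdot\frac{10}9<1$. Write $Sf(t)=\int_0^te^{-(t-\tau)\mathcal A}f(\tau)\,d\tau$.

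**Lemma 8.** *With $C$ independent of $T$,*
$$[\mathcal ASf]+[(Sf)']+\sup_{0<t\le T}\big(\|Sf(t)\|_\infty+\|Sf(t)\|_{H^1}\big)\le C[f].$$
*For every $t_0>0$, the set $\{Sf:[f]\le1\}$ is relatively compact in $C\big([t_0,T];C(\overline\Omega)\times C(\Gamma)\big)$.*

*Proof.* The pointwise bounds follow from (8) and (9). So does the bound $\|Sf(t)\|_{H^2}\le Ct^{-1/8}[f]$.

To estimate $\mathcal ASf$ on $(t/2,t)$, split $f$ at time $t/4$. By (8) and (9), the earlier part contributes at most $Ct^{-1}t^{5/8}[f]$ pointwise. For the later part we use de Simon's theorem [5]. It states that, for a bounded analytic semigroup on a Hilbert space, $f\mapsto\mathcal ASf$ is bounded on $L^q(0,\infty;\mathcal H)$ for $1<q<\infty$. We apply it with $q=10$ to $f\mathbf 1_{(t/4,t)}$. This bounds $[\mathcal ASf]$, and hence also $[(Sf)']$, because $(Sf)'=f-\mathcal ASf$.

Compactness follows from the $H^2$ bound, the bound on the time derivative, and the Aubin–Lions–Simon lemma. $\square$

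After a translation, assume that $\{|x|\le3r_0\}\subset\Omega$. Fix a smooth radial cutoff $0\le\zeta\le1$ that is supported in this ball and equals $1$ for $|x|\le2r_0$. For a vector field $j$, define

$$W_j(x,t)=\int_0^t\int\nabla B_{t-\tau}(x-y)\cdot j(y,\tau)\,dy\,d\tau .$$

**Lemma 9.** *If $j$ is supported in $\{|x|\le r_0\}$, then*
$$\sup_{0<t\le T}\|S(\operatorname{Div}j,0)(t)-(W_j(t),0)\|_\infty\le CT^{5/8}[j].$$

*Proof.* First let $j\in L^2$ be independent of time. For $|x|\ge2r_0$ and $t\le1$, the function $B_t*j$ and each of its spatial derivatives are bounded by $C\|j\|_2$.

Put $\psi(t)=\operatorname{div}(\zeta\,B_t*j)$. Then $(\psi(t),0)\in D(\mathcal A)$, and $(\psi(t),0)\to(\operatorname{Div}j,0)$ in $\mathcal H$ as $t\to0$. Moreover,

$$(\partial_t+\mathcal A)(\psi,0)=\big(\operatorname{div}\big((\Delta^2\zeta-\zeta\Delta^2)(B_t*j)\big),0\big),$$

where $\Delta^2\zeta-\zeta\Delta^2$ denotes the commutator with multiplication by $\zeta$. Its coefficients vanish for $|x|<2r_0$, so the right-hand side has $\mathcal H$-norm at most $C\|j\|_2$. We also have $\|\psi-\operatorname{div}B_t*j\|_\infty\le C\|j\|_2$.

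Duhamel's formula and (8) now give

$$\|e^{-t\mathcal A}(\operatorname{Div}j,0)-(\operatorname{div}B_t*j,0)\|_\infty\le C\|j\|_2 .$$

For time-dependent $j$, integrate this estimate and use (9) with $\gamma=0$. $\square$

## 5. Construction of the solutions

**Proposition 10.** *Let $\ell\ge1$. There are $\Lambda,\eta,h_0>0$ and numbers $e_h>0$ for $0<h\le h_0$, depending only on $\ell$, $\Omega$ and the constants in the boundary conditions, with the following property.*

*Put $\chi(\sigma)=\Lambda\sigma_+^\ell$. Let $0<h\le h_0$, $s>0$, $u_*\in\mathbb R$ and $A=sh^{-6}$. Suppose that*
$$J=[u_*-3AV_*,\ u_*+2s]$$
*is admissible, and that on $J$*
$$m(u)=1+h\,\tilde\chi\Big(\frac{u-u_*}s\Big)+e(u). \tag{10}$$
*Here $\tilde\chi$ and $e$ are continuous, $\tilde\chi=0$ on $(-\infty,0]$, $|\tilde\chi-\chi|\le\eta$ on $[0,2]$, and $|e|\le e_h$. Then uniqueness fails in $J$.*

### Step 1. Constants

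Take $\nu$, $\lambda$ and $\mathcal R$ from Lemma 7. Since $Q$ is a positive definite quadratic form,

$$\Phi(a):=\int_{\mathbb R^3}\chi(1+a-Q(z))\,dz=\Lambda c_\ell(1+a)^{\ell+3/2}\qquad(|a|\le\tfrac12)$$

for some $c_\ell>0$. Choose $\Lambda$ so that $\Phi'(0)=\nu$, and put $a_1=\Phi(0)\int_0^1k$. By Lemma 5, we can fix $R_0$ such that $Q\ge2$ and $Q_h\ge2$ for $|z|\ge R_0$ and all small $h$.

Two further constants, $L>0$ and $\delta\in(0,\frac12]$, are fixed in Step 6. We put $\eta=\delta^2$. We choose $R_1\ge R_0$ such that $Q_h\ge L+2$ for $|z|\ge R_1$ and all small $h$.

The order of the choices is $L$, $R_1$, $\delta$, $h_0$, $e_h$, $T$. **Constants denoted by $C$ are independent of all these choices, and of $h,s,u_*,m,F,G$.** Constants $C_h$ may depend on $h$. Terms $o(1)$ tend to zero as $h\to0$ with $L,R_1,\delta$ fixed, uniformly in everything else.

Define

$$P_R=\{(t^{1/4}Y_h(z),t):|z|\le R,\ 0<t\le T\}.$$

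We take $T$ so small that $P_{R_1}\subset\{|x|\le r_0\}$. The slice of $P_{R_0}$ at time $t$ has volume $Ch^5t^{3/4}$.

### Step 2. The ansatz

Set

$$\bar u(x,t)=\zeta(x)U_h(x/t^{1/4}),\qquad\bar r=\bar u_t+\Delta^2\bar u .$$

Both functions are odd in $x$ and compactly supported in $\Omega$, so they have mean zero. The function $\bar r$ vanishes for $|x|<2r_0$. By (4),

$$\|\bar u(t)\|_{H^1}+t^{3/8}\|\bar u(t)\|_{H^3}+\|\bar r(t)\|_\infty\le C_h . \tag{11}$$

Also $\bar u(t)\to\zeta g_h$ in $L^2$ as $t\to0$. The limit belongs to $H^1(\Omega)$, because $|\nabla g_h|\le C_h/|x|$ and the dimension is three.

Let $c=u_*-AV_*+s(1-a_1)$. We seek solutions of the form

$$u=c+A(\bar u+w),\qquad v=\frac{c-\beta}\alpha+Aw_\Gamma,\qquad\mathbf w=(w,w_\Gamma)=Sf,\qquad[f]<\infty . \tag{12}$$

All of them have the same initial datum,

$$u_0=c+A\zeta g_h,\qquad v_0=(c-\beta)/\alpha .$$

Introduce the coefficients

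$$X=\tilde\chi\Big(\frac{u-u_*}s\Big),\qquad Z=e(u),\qquad N=m(u)F''(u),\qquad N_\Gamma=m_\Gamma G''(v). \tag{13}$$

Substituting (12) and dividing by $A$, we see that (1) and the boundary conditions hold provided

$$f=\big(\operatorname{Div}(j_0+j_1),0\big)+f_2, \tag{14}$$

where

$$j_0=-hX\nabla\Delta\bar u,\qquad j_1=-hX\nabla\Delta w,$$

$$f_2=\Big(-\bar r+\operatorname{Div}\big(N\nabla(\bar u+w)-Z\nabla\Delta(\bar u+w)\big),\ \operatorname{Div}_\Gamma(N_\Gamma\nabla_\Gamma w_\Gamma)\Big).$$

### Step 3. A convex set

Consider triples $(a,\omega,\omega_\Gamma)$ of continuous functions on $(0,T]$, $\overline\Omega\times(0,T]$ and $\Gamma\times(0,T]$, respectively. With locally uniform convergence, they form a Fréchet space. Let $\mathcal C$ be the non-empty closed convex subset defined by

$$|a|\le\delta,\qquad|\omega|\le L,\qquad|\omega|\le\delta^2\ \text{ on }P_{R_1},\qquad|\omega_\Gamma|\le1 .$$

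Given an element of $\mathcal C$, define trial functions

$$\tilde u=c+A\bar u+s(a_1+a+\omega),\qquad\tilde v=\frac{c-\beta}\alpha+s\omega_\Gamma .$$

Then

$$\Theta:=\frac{\tilde u-u_*}s=1+a+\omega-h^{-6}(V_*-\bar u).$$

Take $h$ so small that $h^{-6}V_*\ge L+2$. Since $0\le\zeta\le1$, we have $V_*-\bar u\ge\min\{V_*-U_h(x/t^{1/4}),V_*\}$. By the choice of $R_1$, it follows that $\Theta<0$ outside $P_{R_1}$. On $P_{R_1}$,

$$\Theta=1+a+\omega-Q_h(z)\le2-Q_h(z). \tag{15}$$

Consequently $\Theta\le2$ everywhere, and $\Theta\le0$ outside $P_{R_0}$.

We also have $\Theta\ge-L-2h^{-6}V_*\ge-3h^{-6}V_*$. Hence $\tilde u$ takes values in $J$. For small $h$ the same is true of $\alpha\tilde v+\beta$, because

$$(\alpha\tilde v+\beta-u_*)/s=1-a_1+\alpha\omega_\Gamma-h^{-6}V_* .$$

Now evaluate the coefficients (13) at $(\tilde u,\tilde v)$. Then

$$|X|\le C,\qquad X=0\ \text{ outside }P_{R_0},\qquad|Z|\le e_h,\qquad|N|,|N_\Gamma|\le C_* .$$

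Here $C_*\ge1$ depends on $m,F,G,J$, but not on $T$ or on the element of $\mathcal C$. Note that the size and support of $X$ are controlled independently of $L$ and $R_1$.

### Step 4. The linear problem

With these frozen coefficients and $\mathbf w=Sf$, the right-hand side of (14) is affine in $f$. Lemma 5(c) gives

$$\|j_0(t)\|_2\le Ch\,t^{-3/4}(h^5t^{3/4})^{1/2}=Ch^{7/2}t^{-3/8}.$$

Lemma 8 and (11) give

$$[j_1]\le Ch[f],\qquad[f_2]\le C_h\big(e_h+C_*T^{3/8}\big)(1+[f]).$$

The part of $f_2$ that is linear in $f$ satisfies the same bound with $[f]$ in place of $1+[f]$.

Choose $e_h$, and then $T$, so that

$$C_h\big(e_h+C_*T^{3/8}\big)\le h^7,\qquad T^{5/8}\le h^7 .$$

For small $h$, the right-hand side of (14) is then a contraction in the norm $[\,\cdot\,]$. Its unique fixed point $f$ satisfies

$$[f]+[j_0]\le Ch^{7/2},\qquad[j_1]\le Ch^{9/2},\qquad[f_2]\le Ch^7 . \tag{16}$$

### Step 5. The leading term of $\mathbf w$

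The field $j_1$ is supported in $P_{R_0}$, and $\|\nabla B_t\|_{L^6}=Ct^{-7/8}$. Hölder's inequality with exponents $6,2,3$, followed by (9), gives

$$|W_{j_1}(x,t)|\le C(h^5t^{3/4})^{1/3}\int_0^t(t-\tau)^{-7/8}\|j_1(\tau)\|_2\,d\tau\le Ch^{5/3}[j_1]\le Ch^{6+1/6}.$$

Combining this with Lemmas 8 and 9 and with (16), we obtain

$$\|w-W_{j_0}\|_\infty+\|w_\Gamma\|_\infty\le Ch^{6+1/6}. \tag{17}$$

Write $X^\sharp(z,t)=X(t^{1/4}Y_h(z),t)$. In the integral defining $W_{j_0}$, write the time variable as $t\tau$ and the space variable as $(t\tau)^{1/4}Y_h(z)$. The Jacobian is $t(t\tau)^{3/4}h^5$. The field $j_0$ carries the factor $h(t\tau)^{-3/4}$, and the kernel becomes $t^{-1}\mathbf k$. Therefore

$$h^{-6}W_{j_0}(t^{1/4}x,t)=-\int_0^1\int_{|z|\le R_0}\mathbf k(x,Y_h(z),\tau)\cdot(\nabla\Delta U_h)(Y_h(z))\,X^\sharp(z,t\tau)\,dz\,d\tau .$$

By (17) and the first part of Lemma 6,

$$|h^{-6}w|\le C_1\quad\text{on }\overline\Omega\times(0,T], \tag{18}$$

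where $C_1$ is independent of $L$, $R_1$ and $\delta$. By (17) and the second part of Lemma 6 with $R=R_1$,

$$h^{-6}w(x,t)=(\mathcal K\Xi)(t)+o(1)\quad\text{on }P_{R_1},\qquad\text{where }\ \Xi(t)=\int_{|z|\le R_0}X^\sharp(z,t)\,dz . \tag{19}$$

The leading term in (19) does not depend on $x$.

To evaluate $\Xi$, use (15), Lemma 5(a), and the bounds $|\omega|\le\delta^2$ and $|\tilde\chi-\chi|\le\delta^2$. Since $\chi$ is Lipschitz on $(-\infty,2]$, these give

$$|\Xi(t)-\Phi(a(t))|\le C\delta^2+o(1).$$

Taylor's formula for $\Phi$ then yields

$$|\Xi-\Phi(0)-\nu a|\le C\delta^2+o(1). \tag{20}$$

### Step 6. The fixed point

Put

$$\hat a(t)=h^{-6}w(t^{1/4}y_0,t)-a_1 .$$

For a parameter $\vartheta\in[-\delta/2,\delta/2]$, define $\mathcal T_\vartheta(a,\omega,\omega_\Gamma)=(a^+,\omega^+,\omega_\Gamma^+)$ by

$$a^+=\vartheta\,(t/T)^\lambda+\mathcal R(\hat a-\nu\mathcal Ka),\qquad\omega^+=h^{-6}w-a_1-\hat a,\qquad\omega_\Gamma^+=h^{-6}w_\Gamma .$$

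*Invariance.* By (18), $|\omega^+|\le2C_1$. We fix $L=2C_1$, and this also fixes $R_1$. By (19), $\omega^+=o(1)$ on $P_{R_1}$. By (17), $\omega_\Gamma^+=o(1)$.

The operator $\mathcal K$ maps the constant $\Phi(0)$ to $a_1$. Hence (19) and (20) give $|\hat a-\nu\mathcal Ka|\le C_2\delta^2+o(1)$, with $C_2$ independent of $\delta$. It follows that

$$|a^+|\le\delta/2+C_{\mathcal R}C_2\delta^2+o(1).$$

Fix $\delta\le\frac12$ with $C_{\mathcal R}C_2\delta\le\frac14$. Then choose $h_0$ small enough for all the preceding steps and for the $o(1)$ terms. We obtain $\mathcal T_\vartheta(\mathcal C)\subset\mathcal C$ for every $\vartheta$, with $T$ independent of $\vartheta$.

*Compactness.* The image of $\mathcal T_\vartheta$ is relatively compact by (16) and Lemmas 7 and 8.

*Continuity.* Let a sequence converge in $\mathcal C$. The corresponding coefficients (13) converge pointwise and boundedly. By (16), every subsequence of the corresponding $f_n$ has a further subsequence converging weakly in $L^2(0,T;\mathcal H)$ to some $f$. By lower semicontinuity, $[f]<\infty$.

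Along this subsequence, $Sf_n\rightharpoonup Sf$ in $L^2(0,T;H^3)$, so we can pass to the limit in (14). The uniqueness in Step 4 identifies $f$ as the solution for the limiting coefficients. By Lemma 8, $Sf_n\to Sf$ locally uniformly. Lemma 7 now gives the continuity of $\mathcal T_\vartheta$.

By the Schauder–Tychonoff theorem, $\mathcal T_\vartheta$ has a fixed point $(a,\omega,\omega_\Gamma)\in\mathcal C$. Apply $I-\nu\mathcal K$ to the equation $a=a^+$. This gives $a-\nu\mathcal Ka=\hat a-\nu\mathcal Ka$, so $a=\hat a$. Hence

$$w=h^6(a_1+a+\omega),\qquad w_\Gamma=h^6\omega_\Gamma .$$

The functions $(u,v)$ in (12) therefore coincide with $(\tilde u,\tilde v)$, and they solve the nonlinear problem.

Every function in the range of $\mathcal R$ vanishes at $T$, so $a(T)=\vartheta$. By construction, $\omega(t^{1/4}y_0,t)=0$. Thus (15) gives

$$u(T^{1/4}y_0,T)=u_*+s\big(1+\vartheta-Q_h(0)\big).$$

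Different values of $\vartheta$ therefore give different solutions with the same initial datum.

### Step 7. Regularity and the energy identity

Put $\mathbf u=A\big((\bar u,0)+\mathbf w\big)$. By (11) and Lemma 8, $[\mathcal A\mathbf u]+[\mathbf u']<\infty$. Hence

$$\mathbf u\in L^r(0,T;D(\mathcal A))\cap H^1(0,T;\mathcal H)\qquad\text{for all }r<8/3 .$$

The Lions–Magenes lemma gives $\mathbf u\in C([0,T];\mathcal V)$ and $\frac d{dt}\frac12\mathfrak a(\mathbf u)=(\mathcal A\mathbf u,\mathbf u')_{\mathcal H}$.

The functions $F''(u)$ and $G''(v)$ are bounded, so $\mu,\mu_\Gamma\in L^r(0,T;H^1)$. The usual chain rule in $L^2_tH^1\cap H^1_t(H^1)'$ gives $\frac d{dt}\int_\Omega F(u)=\langle u_t,F'(u)\rangle$, and likewise on $\Gamma$. Adding these identities, we find

$$\frac{dE}{dt}=\langle u_t,\mu\rangle+\langle v_t,\mu_\Gamma\rangle=-\int_\Omega m(u)|\nabla\mu|^2-\int_\Gamma m_\Gamma|\nabla_\Gamma\mu_\Gamma|^2 .$$

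This completes the proof of Proposition 10. $\square$

## 6. Proofs of the theorems

Rescaling time replaces $(m,m_\Gamma)$ by $(m/m_0,m_\Gamma/m_0)$. So, for any fixed $m_0>0$, Proposition 10 also applies when $m/m_0$ has the form (10), with constants that may depend on $m_0$.

**Proof of Theorem 1.** Let $\bar m\in C_+(I)$ and $0<\varepsilon<\frac12\min\bar m$. Fix an interior point $u_*$ of $I$, and take $m_0=\bar m(u_*)$ and $\ell=1$. Choose $h\le h_0$ with $2m_0\Lambda h<\varepsilon$. Then choose $s$ so small that $J\subset I$ and $|\bar m-m_0|<\varepsilon$ on $J$.

On $J$, define

$$\hat m(u)=m_0\big(1+h\chi((u-u_*)/s)\big).$$

Extend $\hat m$ continuously to $I$ by making $\hat m-\bar m$ constant on each component of $I\setminus J$. Then $\hat m\in C_+(I)$ and $\|\hat m-\bar m\|_\infty<2\varepsilon$.

By Proposition 10, uniqueness fails for every $m\in C_+(I)$ with $\|m-\hat m\|_\infty<m_0e_h$. The union of these balls, over all $\bar m$ and $\varepsilon$, is open and dense. $\square$

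**Proof of Theorem 2.** Given $h$, define $s$ by $m_1s^\ell=m_0\Lambda h$. Take $e=0$ and

$$\tilde\chi(\sigma)=\frac1h\Big(\frac{m(u_*+s\sigma)}{m_0}-1\Big).$$

This function vanishes for $\sigma\le0$.

In case (a), $s\to0$ as $h\to0$, so $\tilde\chi\to\chi$ uniformly on $[0,2]$. The interval $J$ is always admissible. Proposition 10 therefore applies for small $h$.

In case (b), $\tilde\chi=\chi$. Fix $h=h_0$. As $m_1\to\infty$, both $s$ and $A$ tend to zero. So $J\subset I$ for large $m_1$, and Proposition 10 applies. $\square$

**Proof of Theorem 3.** Let $u$ be either solution. Since $F'(u)\in L^\infty_tL^2$, elliptic regularity gives $u\in L^2_tH^2$. Agmon's inequality $\|u\|_\infty^2\le C\|u\|_{H^1}\|u\|_{H^2}$ then gives $\|\nabla F'(u)\|_2\le C(1+\|u\|_{H^2})$. Hence $u\in L^2_tH^3$. By (7),

$$M:=1+\|u_1\|_\infty+\|u_2\|_\infty\in L^8(0,T).$$

The difference $w=u_1-u_2$ has mean zero and satisfies (N). Testing its equation with $-\Delta w$ gives

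$$\frac12\frac d{dt}\|\nabla w\|_2^2+\int m(u_2)|\nabla\Delta w|^2=\int\Big((m(u_1)-m(u_2))\nabla\mu_1+m(u_2)\nabla\big(F'(u_1)-F'(u_2)\big)\Big)\cdot\nabla\Delta w .$$

The right-hand side is at most

$$C\Big((\|\nabla\mu_1\|_2+M)\|w\|_\infty+M^2\|\nabla w\|_2\Big)\|\nabla\Delta w\|_2 .$$

By (7), $\|w\|_\infty\le C\|\nabla w\|_2^{3/4}\|\nabla\Delta w\|_2^{1/4}$. Young's inequality therefore yields

$$\frac d{dt}\|\nabla w\|_2^2\le C\big(\|\nabla\mu_1\|_2^{8/3}+M^4\big)\|\nabla w\|_2^2 .$$

The coefficient is integrable in time, so Gronwall's lemma gives $w=0$. $\square$
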